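\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\pa}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\n}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\ho}{\widehat{\otimes}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cBC}{\mathrm{ch}_{\mathrm{BC}}}
\newcommand{\Td}{\mathrm{Td}_{\mathrm{BC}}}
\newcommand{\HBC}{H^{(=)}_{\mathrm{BC}}}
\newcommand{\Trs}{\mathrm{Tr_{s}}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Db}{\mathrm{D^{b}_{coh}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Dir}{\mathsf{D}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
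\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[An elliptic proof of RRG]{An elliptic proof of Riemann-Roch-Grothendieck in Bott-Chern cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the Riemann-Roch-Grothendieck theorem of Bismut, Shen and Wei in Bott-Chern cohomology, for coherent sheaves and arbitrary holomorphic maps of compact complex manifolds. The hypoelliptic Laplacian is replaced by a segment of ordinary Dirac operators, twisted by an exact complex $3$-form.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

For a compact complex manifold $X$, write $K(X)$ for the Grothendieck group of coherent analytic sheaves, and $\HBC(X,\R)$ for the sum of the real Bott-Chern groups of type $(p,p)$. Bismut, Shen and Wei \cite{BSW} extended the Chern character of holomorphic vector bundles to a map $\cBC:K(X)\to\HBC(X,\R)$, and obtained the following result.

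\begin{theorem}\label{thm:main}
For every holomorphic map $f:X\to Y$ of compact complex manifolds and every $\sF\in K(X)$,
\begin{equation}\label{eq:main}
\Td(TY)\,\cBC(f_{!}\sF)=f_{*}\left[\Td(TX)\,\cBC(\sF)\right]
\quad\text{in }\HBC(Y,\R).
\end{equation}
\end{theorem}

Their proof is, to our knowledge, the only one so far. It passes from elliptic superconnections to hypoelliptic ones on the total space of $TX$, and then deforms these again into operators with a quartic potential. The proof given here needs only the classical heat kernel of a Laplacian on a compact manifold.

\subsection{The difficulty}
As usual, $f$ is the composition of its graph embedding with a projection $p:X\times S\to S$. The embedding is easy. For the projection, $\cBC(Rp_{*}\sF)$ is represented by the heat supertrace of a superconnection built from the Dolbeault operator of $X$, and one would like to compute this by local index theory.

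Fix a Hermitian metric on $X$ with fundamental form $\omega$, and put $\theta=i\omega/2$. If $\Dir$ is the Riemannian spin$^{c}$ Dirac operator and $c$ is Clifford multiplication, then
\begin{equation}\label{eq:intro1}
\db+\db^{*}=\Dir+c(\db\theta-\pa\theta).
\end{equation}
The local index theorem tolerates a closed $3$-form in such a formula \cite{B89}. The form in \eqref{eq:intro1} is closed only when $\db\pa\omega=0$. This is why the elliptic argument of \cite[Section 12]{BSW} requires that hypothesis.

\subsection{The method}
Changing one sign in \eqref{eq:intro1} makes the $3$-form exact. There are two ways to do it:
\begin{equation}\label{eq:intro2}
\begin{aligned}
\Dir+c(d\theta)&=\db+\big(\db^{*}+2c(\pa\theta)\big),\\
\Dir-c(d\theta)&=\db^{*}+\big(\db-2c(\db\theta)\big).
\end{aligned}
\end{equation}
These operators need not be self-adjoint, and their Chern forms need not be of type $(p,p)$. However, the first is $\db$ plus an operator of degree $-1$, so its Chern forms lie in the Hodge filtration. Those of the second lie in the conjugate filtration. Two such closed forms, together with a primitive of their difference, determine a Bott-Chern class. A convexity argument shows that in our case this class is $\cBC(Rp_{*}\sF)$.

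The primitive is a Chern-Simons form along the segment $\Dir+s\,c(d\theta)$, $-1\le s\le1$. The whole segment can be viewed as one Dirac operator twisted by the exact form $d(s\theta)$, so local index theory applies to it for every Hermitian metric. This produces a class $\tau_{X}$, independent of $S$ and $\sF$, such that
\begin{equation}\label{eq:intro3}
\cBC(Rp_{*}\sF)=p_{*}\left[\tau_{X}\,\cBC(\sF)\right].
\end{equation}
We never compute the local index density. The identity $\tau_{X}=\Td(TX)$ follows by applying \eqref{eq:intro3} to the diagonal of $X\times X$.

\subsection{Earlier work}
Formula \eqref{eq:main} was proved in Hodge cohomology by O'Brian, Toledo and Tong \cite{OTT} (see also Clausen and Scholze \cite{CS}), and in topological form by Levy \cite{Le}. Grivaux \cite{Gr} and Wu \cite{Wu} treated projective morphisms in Deligne and in rational Bott-Chern cohomology. Bismut \cite{B13} introduced the hypoelliptic method to handle submersions and vector bundles with locally free direct images. Equivariant and orbifold versions of \cite{BSW} are studied in \cite{Xu,MTTW}.

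Many ingredients below are borrowed.
\begin{itemize}
\item The definition of $\cBC$ through Block's superconnections \cite{Bl} is that of Qiang \cite{Qi} and \cite{BSW}. The comparison of a direct image with a finite rank model by means of a cone follows \cite[Section 11]{BSW}, and the construction of the model is a variant of one in \cite{Bl}.
\item Section \ref{sec:emb} is the usual deformation to the normal cone \cite{Fu,Gr,BSW}.
\item The description of Bott-Chern classes by two filtrations is the familiar link with real Deligne cohomology \cite{Bu,Sc}. Secondary classes of connections compatible with a filtration go back at least to Karoubi \cite{Kar}.
\item Section \ref{sec:loc} uses Getzler's rescaling \cite{Ge}, in the presence of a closed $3$-form as in \cite{B89} and of a superconnection as in \cite{Kah,BSW}.
\item Reading off the Todd class from the diagonal is an old idea; see \cite{No,Mar}.
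\end{itemize}
What we believe to be new is the use of the operators \eqref{eq:intro2}, and of the segment joining them, to compute a Bott-Chern class.

Besides standard facts on Bott-Chern cohomology, derived categories and heat kernels, we quote two results. One is Block's theorem, on which the definition of $\cBC$ rests. The other is the identity \eqref{eq:intro1}. No result of \cite{BSW} or \cite{B13} is used, and no form of Riemann-Roch or of the index theorem is assumed.

\subsection{The organization of the paper}
Section \ref{sec:adm} attaches Bott-Chern classes to segments of superconnections. Section \ref{sec:coh} defines $\cBC$ for coherent sheaves and identifies the class of a direct image. Section \ref{sec:emb} deals with embeddings, and Section \ref{sec:loc} contains the local index theorem. Projections are treated in Section \ref{sec:proj}, where Theorem \ref{thm:main} is proved.

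Throughout, $[\ ,\ ]$ is the supercommutator, $\ho$ is the graded tensor product, and $I=[-1,1]$ has coordinate $s$. Complex manifolds are connected, which is no restriction. We work in $\HBC(X)=\bigoplus_{p}H^{p,p}_{\mathrm{BC}}(X,\C)$, of which $\HBC(X,\R)$ is a subspace.

\section{Bott-Chern classes and segments of superconnections}\label{sec:adm}

Here we show that the Bott-Chern class of an antiholomorphic superconnection can be computed from any member of a large convex set of superconnections. Subsection \ref{sub:forms} concerns differential forms. Subsections \ref{sub:dirac} and \ref{sub:admsc} introduce the superconnections, and Subsection \ref{sub:cone} treats cones. In this section, $S$ is a compact complex manifold.

\subsection{Admissible forms}\label{sub:forms}
The group $H^{p,p}_{\mathrm{BC}}(S,\C)$ is the quotient of the closed $(p,p)$-forms by the image of $\db\pa$. We use two standard facts \cite[Section 2]{Sc}. First, currents give the same groups. This defines push-forwards, which satisfy the projection formula. Second, the class $\{\beta\}$ of a smooth closed form is given by orthogonal projection on a finite-dimensional space of smooth forms. Hence it depends continuously on $\beta$ for the topology of currents.

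We say that a form of type $(p,q)$ has \emph{weight} $q-p$, and we split a form on $S$ as $\gamma=\gamma_{<0}+\gamma_{0}+\gamma_{>0}$ according to weight. If $\alpha$ is a form on $S\times I$, let $\alpha^{\pm}$ be its restrictions to $s=\pm1$, and let $\int_{I}\alpha$ be its integral over $I$, with $ds$ placed on the left. Thus
\begin{equation}\label{eq:stokes}
\alpha^{+}-\alpha^{-}=d\int_{I}\alpha+\int_{I}d\alpha.
\end{equation}

\begin{definition}
A smooth even form $\alpha$ on $S\times I$ is \emph{admissible} if it is closed, $\alpha^{+}$ has weights $\le0$, and $\alpha^{-}$ has weights $\ge0$.
\end{definition}

If $\alpha$ is admissible, then $\gamma=\int_{I}\alpha$ is odd, so $\gamma_{0}=0$. By \eqref{eq:stokes}, we may put
\begin{equation}\label{eq:class}
\langle\alpha\rangle=\alpha^{+}-d\gamma_{<0}=\alpha^{-}+d\gamma_{>0}.
\end{equation}
The first expression has weights $\le0$ and the second has weights $\ge0$. So $\langle\alpha\rangle$ is a closed form of weight $0$. We denote its class by $\{\alpha\}\in\HBC(S)$. If $\alpha$ is the pull-back of a closed form of weight $0$ on $S$, this is the usual class of that form.

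\begin{proposition}\label{prop:forms}
The linear map $\alpha\mapsto\{\alpha\}$ has the following properties.
\begin{enumerate}
\item If $\eta$ is odd, $\eta^{+}$ has weights $<0$ and $\eta^{-}$ has weights $>0$, then $\{d\eta\}=0$.
\item A smooth uniform limit of admissible forms is admissible, and its class is the limit of their classes.
\item Let $\alpha_{u}$, $u>0$, be admissible forms with the same class. Assume that $\alpha_{u}=\sum_{j=0}^{J}u^{-j}\beta_{j}+o(1)$ uniformly as $u\to0$, with smooth $\beta_{j}$. Then $\beta_{0}$ is admissible and has this class.
\item Let $X$ be a compact complex manifold, and let $p,q$ be the projections of $X\times S$ on $S,X$. If $\tau$ is admissible on $X\times I$, and $\beta$ is closed of weight $0$ on $X\times S$, then $p_{*}(q^{*}\tau\wedge\beta)$ is admissible, with class $p_{*}(q^{*}\{\tau\}\{\beta\})$.
\end{enumerate}
\end{proposition}

\begin{proof}
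(1) Put $\zeta=\int_{I}\eta$, an even form. By \eqref{eq:stokes}, $\gamma=\int_{I}d\eta$ equals $\eta^{+}-\eta^{-}-d\zeta$. Thus $\gamma_{<0}=\eta^{+}-d\zeta_{<0}-\pa\zeta_{0}$, and $\langle d\eta\rangle=\db\pa\zeta_{0}$.

(2) Admissibility passes to the limit, and the forms \eqref{eq:class} converge as currents.

(3) If $J>0$, then $u^{J}\alpha_{u}\to\beta_{J}$. By (2), $\beta_{J}$ is admissible with class $0$. Subtract $u^{-J}\beta_{J}$ and repeat until $J=0$, where (2) applies again.

(4) The map $\tau\mapsto p_{*}(q^{*}\tau\wedge\beta)$ preserves weights, and commutes with $d$, with $\int_{I}$ and with restriction to $s=\pm1$.
\end{proof}

\subsection{Superconnections of Dirac type}\label{sub:dirac}
Let $X$ be a compact Hermitian complex manifold, possibly a point. Let $D$ and $G$ be $\Z$-graded Hermitian vector bundles of finite rank on $X\times S$ and on $S$, with unitary connections that preserve the gradings. For $y\in S$, put
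\[
\cD_{y}=\Omega^{0,\bullet}\big(X,D|_{X\times\{y\}}\big),\qquad\cV=G\oplus\cD.
\]
Then $\cV$ is a $\Z$-graded bundle on $S$, with an $L^{2}$ metric and a unitary connection $\n^{S}=\n''^{S}+\n'^{S}$. The $(0,1)$ part of the connection of $D$ along $X$ is an operator $\n''^{X}$ on $\cD$, which we extend by $0$ on $G$. Its square need not vanish.

An operator on $\cV_{y}$ will be called \emph{elementary} if it is the sum of an endomorphism of the bundle $\Lambda(\overline{T^{*}X})\ho D$ and of an operator with smooth kernel. Blocks that involve $G$ and have smooth coefficients count as smooth kernels. A superconnection \cite{Qu} on $\cV$ over $S\times I$ is \emph{of Dirac type} if it has the form
\begin{equation}\label{eq:diractype}
A=\n^{S}+ds\,\pa_{s}+a\,\n''^{X}+b\,(\n''^{X})^{*}+Z.
\end{equation}
Here $a,b$ are smooth positive functions of $s$, and $Z$ is a smooth form on $S\times I$ with elementary values, of odd total parity. These superconnections form a convex set.

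Along each fibre, $A^{2}$ is a generalized Laplacian plus an operator with smooth kernel. By \cite[Chapter 9 and its Appendix]{BGV}, for $u>0$ the operator $\exp(-uA^{2})$ has a smooth kernel that depends smoothly on all parameters. Moreover $\Trs\exp(-A^{2})$ is a closed even form, and for a smooth family $A_{r}$,
\begin{equation}\label{eq:CS}
\frac{\pa}{\pa r}\Trs\exp(-A_{r}^{2})=-d\,\Trs\Big[\frac{\pa A_{r}}{\pa r}\exp(-A_{r}^{2})\Big].
\end{equation}
No self-adjointness is needed for these facts. Let $\varphi_{u}$ multiply $2k$-forms by $(2i\pi u)^{-k}$, and put
\begin{equation}
\ch_{u}(A)=\varphi_{u}\Trs\exp(-uA^{2}).
\end{equation}

\subsection{Admissible superconnections}\label{sub:admsc}
The \emph{degree} of an operator valued form on $S$ is the weight of the form plus the degree of the operator on $\cV$. We give $\n''^{S}$ and $\n'^{S}$ the degrees $1$ and $-1$. The supertrace of an element of degree $k$ is a form of weight $k$.

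An \emph{antiholomorphic superconnection} on $\cV$ is an operator of degree $1$
\[
A''=\n''^{S}+a\,\n''^{X}+Z'',\qquad(A'')^{2}=0,
\]
where $a>0$ is constant and $Z''$ is a $(0,\bullet)$-form with elementary values. Let $*$ be the antilinear anti-automorphism that is the adjoint on operators, sends a $1$-form $e$ to $-\overline{e}$, and exchanges $\n''^{S}$ and $\n'^{S}$. Then $A'=(A'')^{*}$ has degree $-1$ and $(A')^{2}=0$.

\begin{definition}
A superconnection $A$ of Dirac type is \emph{admissible for} $A''$ if its restrictions $A^{\pm}$ to $s=\pm1$ are such that $A^{+}-A''$ has degrees $<0$, and $A^{-}-A'$ has degrees $>0$.
\end{definition}

For instance, the pull-back of $A''+A'$ to $S\times I$ is admissible.

Let $N^{\cV}$ act on $\cV$ by the total degree. Let $N^{X}$ act on $\cD$ by the degree in $\Lambda(\overline{T^{*}X})$, and by $0$ on $G$. Let $\Pi^{G}$ be the projection on $G$.

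\begin{theorem}\label{thm:adm}
If $A$ is admissible for $A''$, the form $\ch_{u}(A)$ is admissible. Its class $\cBC(A'')\in\HBC(S)$ depends neither on $A$ nor on $u>0$. If $N$ is a real linear combination of $N^{\cV},N^{X},\Pi^{G}$, then
\begin{equation}\label{eq:gauge}
\cBC(e^{N}A''e^{-N})=\cBC(A'').
\end{equation}
\end{theorem}

\begin{proof}
Since $(A'')^{2}=0$, the curvature $(A^{+})^{2}$ has degrees $\le0$. In other words, it preserves the finite increasing filtration of $\Lambda(T^{*}_{\C}S)\ho\cV$ by degree. So does its heat operator, whose supertrace therefore has weights $\le0$. The same argument applies at $s=-1$, with the inequalities reversed. Hence $\ch_{u}(A)$ is admissible.

First take $u=1$. The segment $A_{r}$ between two admissible superconnections consists of admissible superconnections. The derivative $\pa A_{r}/\pa r$ has degrees $<0$ at $s=1$, and degrees $>0$ at $s=-1$. By \eqref{eq:CS} and Proposition \ref{prop:forms}(1), $\{\ch_{1}(A)\}$ is independent of $A$.

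The adjoint of $e^{N}A''e^{-N}$ is $e^{-N}A'e^{N}$. Therefore $e^{sN}Ae^{-sN}$, which is of Dirac type, is admissible for $e^{N}A''e^{-N}$. It has the same Chern form as $A$, and \eqref{eq:gauge} follows.

Finally, let $\psi$ multiply $k$-forms by $u^{-k/2}$, and put $A_{u}=u^{1/2}\psi A\psi^{-1}$. Then $\ch_{u}(A)=\ch_{1}(A_{u})$. The parts of form degree $k$ of $A''$ and $A'$ have degrees $1-k$ and $k-1$ on $\cV$, and both are multiplied by $u^{(1-k)/2}$. So $A_{u}$ is admissible for $e^{N}A''e^{-N}$, with $N=\frac12(\log u)N^{\cV}$. By \eqref{eq:gauge}, the class is independent of $u$.
\end{proof}

In particular, $\cBC(A'')$ is represented by the closed form $\ch_{1}(A''+A')$ of weight $0$. This form is real, because $(A''+A')^{2}$ is fixed by $*$.

\subsection{Cones}\label{sub:cone}
Let $v$ be the part of $A''$ of form degree $0$ on $S$. Then $v^{2}=0$, and $\square=(v+v^{*})^{2}$ is self-adjoint and elliptic. By Hodge theory, the cohomology of $(\cV_{y},v)$ is the finite-dimensional space $\ker\square_{y}$.

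\begin{proposition}\label{prop:cone}
\begin{enumerate}
\item If $(\cV_{y},v)$ is exact for all $y\in S$, then $\cBC(A'')=0$.
\item Assume that $A''$ preserves the forms with values in $\cD$, and so induces $A''_{\cD}$ on $\cD$ and $A''_{G}$ on the quotient $G$. Then $\cBC(A'')=\cBC(A''_{G})+\cBC(A''_{\cD})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $P=\exp(-(A''+A')^{2})=e^{-\square}+P_{+}$, where $P_{+}$ has positive form degree. As $S$ is compact, there is $\lambda\in\,]0,1[$ with $\|e^{-\square}\|\le\lambda$ on $S$, and the trace norm of $P$ is bounded. A product with more than $m=\dim_{\R}S$ factors $P_{+}$ vanishes. So $\|P^{k}\|=O(k^{m}\lambda^{k})$, and $\ch_{k}(A''+A')=\varphi_{k}\Trs[P\,P^{k-1}]$ tends uniformly to $0$ as the integer $k$ tends to infinity. The class of this form is $\cBC(A'')$ for every $k$.

(2) Conjugation by $r^{-\Pi^{G}}$ multiplies the off-diagonal block of $A''$ by $r>0$. By \eqref{eq:gauge}, it does not change the class. Let $r\to0$ and use Proposition \ref{prop:forms}(2).
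\end{proof}

\section{The Chern character of coherent sheaves}\label{sec:coh}

Subsection \ref{sub:block} recalls Block's theorem and derives from it the properties of $\cBC$ that we need. Subsection \ref{sub:direct} shows that the infinite rank construction of Section \ref{sec:adm} computes the Chern character of a direct image.

\subsection{The construction of $\cBC$}\label{sub:block}
Let $M$ be a compact complex manifold. Consider pairs $\sE=(D,B'')$, where $D$ is a $\Z$-graded smooth vector bundle of finite rank on $M$ and $B''$ is an antiholomorphic superconnection on $D$. This is the case of Section \ref{sec:adm} in which $X$ is a point and $S=M$. We also write $\sE$ for the complex of sheaves of $\cO_{M}$-modules $(\Omega^{0,\bullet}(\cdot,D),B'')$. Morphisms are the $\Omega^{0,\bullet}$-linear chain maps, and homotopies are also $\Omega^{0,\bullet}$-linear. Cones, pull-backs and tensor products of pairs are defined in the obvious way.

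The following is \cite[Theorem 4.3, and the proof of Lemma 4.5]{Bl}.

\begin{theorem}[Block]\label{thm:block}
Every pair $\sE$ is locally isomorphic to the Dolbeault complex of a bounded complex of holomorphic vector bundles. Passing to complexes of sheaves gives an equivalence of triangulated categories from the homotopy category of pairs to the bounded derived category $\Db(M)$ of $\cO_{M}$-modules with coherent cohomology.
\end{theorem}

Given $\sF\in\Db(M)$, choose $\sE\simeq\sF$ and a Hermitian metric on $D$, and put
\begin{equation}\label{eq:defch}
\cBC(\sF)=\cBC(B'')=\{\ch_{1}(B''+B')\}.
\end{equation}
This is the class defined in \cite[Section 8]{BSW}. For a holomorphic vector bundle, it is the class of the usual Chern character form.

\begin{proposition}\label{prop:ch}
The class \eqref{eq:defch} is independent of the choices, and is additive on distinguished triangles. In particular, it is defined on $K(M)$. For $f:M'\to M$ holomorphic,
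\[
\cBC(Lf^{*}\sF)=f^{*}\cBC(\sF),\qquad
\cBC(\sF_{1}\otimes^{L}\sF_{2})=\cBC(\sF_{1})\,\cBC(\sF_{2}).
\]
\end{proposition}

\begin{proof}
Let $\phi:\sE_{1}\to\sE_{2}$ be a morphism, and choose any metrics. By Proposition \ref{prop:cone}(2), the class of the cone of $\phi$ is $\cBC(B''_{2})-\cBC(B''_{1})$. If $\phi$ is a homotopy equivalence, so is its part of form degree $0$ at each point, and the class of the cone vanishes by Proposition \ref{prop:cone}(1). With Theorem \ref{thm:block}, this gives independence and additivity.

There are natural maps from the derived pull-back and the derived tensor product of the complexes of sheaves to the pull-back and the tensor product of the pairs. They are quasi-isomorphisms: by Theorem \ref{thm:block}, it suffices to check this for complexes of holomorphic vector bundles, where it is the Dolbeault lemma. For the induced metrics, the two formulas then hold for the forms in \eqref{eq:defch}.
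\end{proof}

\subsection{Direct images}\label{sub:direct}
Let $M=X\times S$, with projections $p,q$ on $S,X$. Let $\sE=(D,B'')$ be a pair on $M$, and choose metrics on $TX$ and $D$. Since $\Omega^{0,\bullet}(M,D)=\Omega^{0,\bullet}(S,\cD)$, the operator $B''$ is also an antiholomorphic superconnection $A''$ on $\cD$. The corresponding complex of sheaves on $S$ is $p_{*}\sE$. It represents $Rp_{*}\sE$, because $\sE$ consists of soft sheaves.

\begin{theorem}\label{thm:direct}
We have $Rp_{*}\sE\in\Db(S)$ and $\cBC(Rp_{*}\sE)=\cBC(A'')$.
\end{theorem}

\begin{proof}
\emph{Step 1.} We enlarge $(\cD,v)$ to a family of exact complexes $\cV=G\oplus\cD$, with $G$ of finite rank and $\cD$ a subcomplex. Suppose that $\cV$ is already exact in degrees $>k$ at all points of $S$. This holds for $G=0$ and $k$ large. Then $\square$ is invertible in degree $k+1$, and $\Pi=1-v^{*}\square^{-1}v$ is a smooth family of projections of $\cV^{k}$ onto its cocycles.

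Given $y\in S$, take cocycles that span the cohomology of degree $k$ at $y$, extend them to smooth sections over $S$, and apply $\Pi$. Add to $G$ a trivial bundle in degree $k-1$, whose basis is mapped by $v$ to these sections. The new complex is exact in degree $k$ at $y$. It is so near $y$ as well, since invertibility of $\square$ is an open condition. Finitely many such additions give exactness in degree $k$ on all of $S$, and they do not affect the higher degrees.

Continue down to the lowest degree $k_{0}$ of $\cD$. The complex now starts in degree $k_{0}-1$, where it has finite rank. Its cocycles in this degree form a vector bundle, the image of $\Pi$. Adding a copy of this bundle in degree $k_{0}-2$ makes $\cV$ exact. Put $h=v^{*}\square^{-1}$, so that $[v,h]=1$.

\emph{Step 2.} We extend $A''$ to an antiholomorphic superconnection $\widetilde{A}''$ on $\cV$, whose part of form degree $0$ is $v$. Start with $\widetilde{A}''=A''$ on $\cD$, and $\widetilde{A}''=\n''^{S}+v$ on $G$. The square $(\widetilde{A}'')^{2}$ is linear over $\Omega^{0,\bullet}(S)$ and vanishes on $\cD$. Let $R$ be its part of lowest form degree $k\ge1$. The identity $[\widetilde{A}'',(\widetilde{A}'')^{2}]=0$ gives $[v,R]=0$, whence $[v,hR]=R$. Replacing $\widetilde{A}''$ by $\widetilde{A}''-hR$ changes nothing on $\cD$, and the new square has form degrees $>k$. After finitely many steps, the square is $0$.

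\emph{Step 3.} The chain map $[\widetilde{A}'',h]$ is null-homotopic. It is also invertible, being $1$ plus terms of positive form degree. So the complex of sheaves defined by $(\cV,\widetilde{A}'')$ is exact. Its quotient by $p_{*}\sE$ is a pair $\mathscr G=(G,A''_{G})$ of finite rank, and thus $Rp_{*}\sE\simeq\mathscr G[-1]$. By Proposition \ref{prop:cone}, $\cBC(A''_{G})+\cBC(A'')=\cBC(\widetilde{A}'')=0$, which gives the result.
\end{proof}

\section{The case of embeddings}\label{sec:emb}

For embeddings, we need only the Chern character of the structure sheaf of a submanifold. It is obtained from Proposition \ref{prop:ch} by deformation to the normal cone.

\begin{theorem}\label{thm:emb}
If $j:X\to Y$ is an embedding of compact complex manifolds with normal bundle $N$, then $\cBC(j_{*}\cO_{X})=j_{*}\big[\Td(N)^{-1}\big]$.
\end{theorem}

\begin{proof}
We may assume that $N$ has rank $r\ge1$. Let $W$ be the blow-up of $Y\times\mathbf{P}^{1}$ along $X\times\{\infty\}$. The fibre of $W\to\mathbf{P}^{1}$ over $0$ is $Y$. The fibre over $\infty$ is the reduced divisor $P+\widetilde{Y}$, where $\pi:P=\mathbf{P}(N\oplus\C)\to X$ is the projective completion of $N$ and $\widetilde{Y}$ is the blow-up of $Y$ along $X$. The strict transform of $X\times\mathbf{P}^{1}$ misses $\widetilde{Y}$. It meets $Y$ transversally along $X$, and $P$ transversally along the zero section $X_{\infty}$.

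Let $\alpha\in\HBC(W)$ be the Chern character of the structure sheaf of this strict transform. By transversality and Proposition \ref{prop:ch}, the restrictions of $\alpha$ to $Y$, $P$, $\widetilde{Y}$ are $\cBC(j_{*}\cO_{X})$, $\beta=\cBC(\cO_{X_{\infty}})$, and $0$. By the Poincar\'e-Lelong formula, the currents $\delta_{Y}$ and $\delta_{P}+\delta_{\widetilde{Y}}$ have the same Bott-Chern class. Multiplying by $\alpha$ and pushing forward to $Y$, we find
\begin{equation}\label{eq:emb1}
\cBC(j_{*}\cO_{X})=j_{*}\pi_{*}\beta.
\end{equation}

Consider the tautological sequence $0\to L\to\pi^{*}N\oplus\C\to Q\to0$ on $P$. The image of $1\in\C$ is a section of $Q$ that vanishes transversally along $X_{\infty}$. Its Koszul complex resolves $\cO_{X_{\infty}}$, so that
\begin{equation}\label{eq:emb2}
\beta=\sum_{k}(-1)^{k}\cBC(\Lambda^{k}Q^{*})=c_{r}(Q)\,\Td(Q)^{-1}.
\end{equation}
The second equality is an identity of invariant polynomials, and so holds for Chern forms.

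Put $\xi=c_{1}(L)\in\HBC(P)$. Since $L$ is trivial on $X_{\infty}$, we have $\beta e^{\xi}=\beta$, and hence $\beta\xi=0$. Also $\cBC(Q)=\pi^{*}\cBC(N)+1-e^{\xi}$. As the Todd class is a polynomial in the components of the Chern character, $\Td(Q)\equiv\pi^{*}\Td(N)$ modulo $\xi$. By \eqref{eq:emb2},
\[
(\pi_{*}\beta)\,\Td(N)=\pi_{*}\big[\beta\,\Td(Q)\big]=\pi_{*}c_{r}(Q).
\]
The right-hand side has degree $0$. It is the Euler number of $Q$ on a fibre of $\pi$, where our section has a single simple zero, and so it equals $1$. We conclude by \eqref{eq:emb1}.
\end{proof}

\section{A local index theorem}\label{sec:loc}

This section contains the analytic core of the proof. The operators and the result are introduced in Subsection \ref{sub:ops}. Subsection \ref{sub:lich} gives a Lichnerowicz formula, Subsection \ref{sub:heat} recalls how heat coefficients are computed, and Subsection \ref{sub:proof} contains the proof.

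We fix a compact Hermitian complex manifold $X$ of dimension $n$. In this section only, $S$ is an arbitrary real manifold, and $B=\n^{D}+C$ is an arbitrary superconnection on a $\Z_{2}$-graded vector bundle $D$ over $X\times S$. Here $\n^{D}$ is a connection that preserves the grading, and $C$ is an odd $\End(D)$-valued form.

\subsection{The operators $\bA_{\ep}$}\label{sub:ops}
Let $e_{1},\dots,e_{2n}$ be an orthonormal frame of $T_{\R}X$, with dual frame $e^{i}$, and let $\iota_{i}$ be contraction by $e_{i}$. For a covector $\xi$ of type $(1,0)$, define operators on $\Lambda(\overline{T^{*}X})$ by
\[
c(\overline{\xi})=\overline{\xi}\wedge,\qquad c(\xi)=-(\overline{\xi}\wedge)^{*}.
\]
Then $[c(e^{i}),c(e^{j})]=-\delta_{ij}$. Setting $c(e^{i_{1}}\wedge\dots\wedge e^{i_{k}})=c(e^{i_{1}})\cdots c(e^{i_{k}})$ for distinct indices gives a linear isomorphism
\[
c:\Lambda(T^{*}_{\C}X)\to\End\,\Lambda(\overline{T^{*}X}).
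\]
It is $U(n)$-equivariant, so it takes forms of weight $k$ to operators of degree $k$. If $dx$ is the volume form and $\alpha^{(k)}$ is the part of degree $k$ of $\alpha$, then
\begin{equation}\label{eq:trace}
\Trs[c(\alpha)]\,dx=(-i)^{n}\alpha^{(2n)}.
\end{equation}

The Levi-Civita connection and the Chern connection of $\det TX$ induce the spin$^{c}$ connection on $\Lambda(\overline{T^{*}X})$. Let $\n$ be its tensor product with $\n^{D}$. Let $\n^{S}$ be the part of $\n$ along $S$, and let $\Dir=\sum c(e^{i})\n_{e_{i}}$ be the fibrewise Dirac operator.

Put $\omega=\langle\cdot,J\cdot\rangle$ and $\theta=i\omega/2$. When $\n^{D}$ is unitary,
\begin{equation}\label{eq:bismut}
\n''^{X}+(\n''^{X})^{*}=\Dir+c(\db\theta-\pa\theta).
\end{equation}
For the Chern connection of a holomorphic bundle, this is \cite[Theorem 2.2]{B89}; see also \cite[Theorem 1.4.5]{MM}. The general case follows locally from that of the trivial bundle, since both sides change by $c(\Gamma)$ when the unitary connection changes by $\Gamma$. The value of the constant in $\theta$ will play no role.

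For $\ep>0$ and $\alpha\in\Lambda^{k}(T^{*}_{\C}X)$, put $c_{\ep}(\alpha)=\ep^{k}c(\alpha)$. We extend $c_{\ep}$ to $\End(D)$-valued forms on $X\times S\times I$, letting it act as the identity on $\End(D)$ and on the forms of $S\times I$. Put
\begin{equation}\label{eq:defA}
\begin{gathered}
H=d(s\theta)=s\,d\theta+ds\wedge\theta,\qquad F=C+\ep^{-2}H,\\
\bA_{\ep}=\n^{S}+ds\,\pa_{s}+\ep\Dir+c_{\ep}(F).
\end{gathered}
\end{equation}
This is a superconnection on $\cD$ over $S\times I$, and its square is a fibrewise generalized Laplacian. The form $\ch_{u}(\bA_{\ep})$ is closed. As $u\to0$, it has a locally uniform asymptotic expansion in integer powers of $u$, recalled below. We denote the constant term by $\ch^{0}(\bA_{\ep})$. In the same way, the constant term of $\ch_{u}(B)$ is
\begin{equation}\label{eq:ch0B}
\ch^{0}(B)=\sum_{k}\frac{1}{(2i\pi)^{k}\,k!}\Trs\big[(-B^{2})^{k}\big]^{(2k)}.
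\end{equation}

\begin{theorem}\label{thm:local}
There is an admissible form $\tau$ on $X\times I$, depending only on the metric of $X$, such that for all $S$ and $B$, locally uniformly on $S\times I$,
\begin{equation}\label{eq:local}
\lim_{\ep\to0}\ch^{0}(\bA_{\ep})=p_{*}\big[q^{*}\tau\wedge\ch^{0}(B)\big].
\end{equation}
\end{theorem}

\subsection{A Lichnerowicz formula}\label{sub:lich}
Let $|\alpha|$ be the total parity of $\alpha$. The Clifford relations give the product rule
\begin{equation}\label{eq:wick}
c_{\ep}(\alpha)c_{\ep}(\beta)=c_{\ep}\Big(\alpha\beta+(-1)^{|\alpha|}\frac{\ep^{2}}{2}\sum_{i}\iota_{i}\alpha\,\iota_{i}\beta+\sum_{k\ge2}\ep^{2k}\mu_{k}(\alpha,\beta)\Big).
\end{equation}
The bilinear map $\mu_{k}$ is independent of $\ep$ and lowers the form degree by $2k$. If $a$ is a scalar $2$-form on $X\times I$ and $\delta_{a}=\sum_{i}\iota_{i}a\wedge\iota_{i}$, they also give
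\begin{equation}\label{eq:comm}
[c_{\ep}(e^{i}),c_{\ep}(\beta)]=-\ep^{2}c_{\ep}(\iota_{i}\beta),\qquad
[\ep^{-2}c_{\ep}(a),c_{\ep}(\beta)]=c_{\ep}(\delta_{a}\beta).
\end{equation}
Note that $\delta_{a}$ preserves the form degree and does not depend on $\ep$.

Below, a sum of squares of covariant derivatives stands for the corresponding Bochner Laplacian.

\begin{proposition}\label{prop:lich}
There is a scalar $2$-form $\rho$ on $X\times I$, depending only on the metric, such that
\begin{equation}\label{eq:lich}
\bA_{\ep}^{2}=-\frac{\ep^{2}}{2}\sum_{i}\big(\n_{e_{i}}+c_{\ep}(\iota_{i}F)\big)^{2}+c_{\ep}\big(B^{2}+\rho+\ep^{2}R_{\ep}\big),
\end{equation}
where the $\End(D)$-valued form $R_{\ep}$ is a polynomial in $\ep$.
\end{proposition}

\begin{proof}
Put $A_{0}=\n^{S}+ds\,\pa_{s}+\ep\Dir$. Let $\kappa$ be the scalar curvature, and let $R^{\det}$ be the curvature of $\det TX$. The metric of $X$ is constant over $S\times I$, so the classical Lichnerowicz formula \cite[Theorem 3.52]{BGV} gives
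\[
A_{0}^{2}=-\frac{\ep^{2}}{2}\sum_{i}\n_{e_{i}}^{2}+\frac{\ep^{2}\kappa}{8}+c_{\ep}\big((\n^{D})^{2}+\tfrac12R^{\det}\big).
\]
The Levi-Civita connection has no torsion. By \eqref{eq:wick} and \eqref{eq:comm},
\[
[A_{0},c_{\ep}(F)]=c_{\ep}\big([\n^{D},F]\big)-\frac{\ep^{2}}{2}\sum_{i}c_{\ep}(\iota_{i}\n_{e_{i}}F)-\ep^{2}\sum_{i}c_{\ep}(\iota_{i}F)\n_{e_{i}}.
\]
Here $[\n^{D},F]$ is the exterior covariant derivative on $X\times S\times I$. \emph{Because $dH=0$}, it equals $[\n^{D},C]$. Completing the square, we obtain the first term in the right-hand side of \eqref{eq:lich}, plus
\begin{multline*}
\frac{\ep^{2}\kappa}{8}+c_{\ep}\big((\n^{D})^{2}+[\n^{D},C]+\tfrac12R^{\det}\big)\\
+c_{\ep}(F)^{2}+\frac{\ep^{2}}{2}\sum_{i}c_{\ep}(\iota_{i}F)^{2}.
\end{multline*}
Expand the last two terms by \eqref{eq:wick}. As $F$ is odd, the two multiples of $\sum_{i}(\iota_{i}F)^{2}$ cancel. What remains is
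\[
c_{\ep}\Big(F^{2}+\sum_{k\ge2}\ep^{2k}\nu_{k}(F,F)\Big),
\]
where $\nu_{k}$ is bilinear, independent of $\ep$, and lowers the form degree by $2k$. Since $H$ is an odd scalar form, $F^{2}=C^{2}$. The sum over $k$ is a polynomial in $\ep^{2}$, whose constant term is the $2$-form $\nu_{2}(H,H)$. We get \eqref{eq:lich} with $\rho=\frac12R^{\det}+\nu_{2}(H,H)$.
\end{proof}

\subsection{Heat coefficients}\label{sub:heat}
Let $L$ be a generalized Laplacian on a compact Riemannian manifold of dimension $2n$. In normal coordinates $U$ centred at $x$, and in any local trivialization, write
\[
L=-\frac12\sum g^{ij}\pa_{i}\pa_{j}+\sum b_{i}\pa_{i}+b,
\]
with matrix valued $b_{i},b$. Consider formal solutions of $(\pa_{u}+L)k=0$ of the form
\[
k=(2\pi u)^{-n}e^{-|U|^{2}/2u}\sum_{j\ge0}u^{j}\Psi_{j}(U),\qquad\Psi_{0}(0)=1.
\]
Since $\sum_{j}g^{ij}U^{j}=U^{i}$, the equation amounts to
\begin{equation}\label{eq:transport}
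\Big(\sum U^{i}\pa_{i}+j+m\Big)\Psi_{j}=-L\Psi_{j-1},\qquad m=\frac12\sum g^{ii}-n-\sum b_{i}U^{i},
\end{equation}
with $\Psi_{-1}=0$. As $m(0)=0$, these equations have a unique solution in formal power series. Each $\Psi_{j}(0)$ is a universal noncommutative polynomial in finitely many Taylor coefficients of $g^{ij},b_{i},b$ at $0$.

By \cite[Theorems 2.26 and 2.30]{BGV}, as $u\to0$ the heat kernel satisfies
\begin{equation}\label{eq:heat}
e^{-uL}(x,x)\sim(2\pi u)^{-n}\sum_{j\ge0}u^{j}\Psi_{j}(0).
\end{equation}
The expansion is uniform in $x$, and locally uniform in any parameters on which $L$ depends smoothly.

\subsection{A proof of Theorem \ref{thm:local}}\label{sub:proof}
If $g$ is the metric of $X$, then $\bA_{\ep}^{2}$ is a generalized Laplacian for the metric $g/\ep^{2}$. By \eqref{eq:heat}, its heat kernel with respect to $dx$ has an expansion
\begin{equation}\label{eq:Phi}
\exp(-u\bA_{\ep}^{2})(x,x)\sim(2\pi u\ep^{2})^{-n}\sum_{j\ge0}u^{j}c_{\ep}(\Phi_{j,\ep}).
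\end{equation}
This defines smooth $\End(D)$-valued forms $\Phi_{j,\ep}$ on $X\times S\times I$. By \eqref{eq:trace},
\begin{equation}\label{eq:ch0A}
\ch^{0}(\bA_{\ep})=p_{*}\sum_{j}(2i\pi)^{-j}\Trs[\Phi_{j,\ep}]^{(2j)}.
\end{equation}
The sum is finite for reasons of degree.

\emph{Step 1: a trivialization.} Fix $(x,y,s)$, and let $U$ be normal coordinates for $g$ centred at $x$. Trivialize $T_{\R}X$ and $\Lambda(\overline{T^{*}X})\ho D$ by radial parallel transport, for the Levi-Civita connection and for $\n$. Clifford multiplication is then constant. The connection form of $\n$ is the sum of an $\End(D_{x,y})$-valued $1$-form and of $\ep^{-2}c_{\ep}(\Gamma)$. Here $\Gamma$ is the $\Lambda^{2}(T^{*}_{x}X)$-valued $1$-form that comes from the Levi-Civita connection, and $\Gamma(0)=0$.

The connection in \eqref{eq:lich} has a further singular term $\ep^{-2}c_{\ep}(\iota_{i}H)$, which need not vanish at $U=0$. To correct this, put $a(U)=\iota_{U}H_{x,s}$, and make the gauge transformation
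\[
\gamma(U)=\exp\big(-\ep^{-2}c_{\ep}(a(U))\big),\qquad\gamma(0)=1.
\]
By \eqref{eq:comm},
\[
\gamma^{-1}c_{\ep}(\beta)\gamma=c_{\ep}(e^{\delta_{a}}\beta),\qquad
\gamma^{-1}\pa_{i}\gamma=-\ep^{-2}c_{\ep}\Big(\int_{0}^{1}e^{r\delta_{a}}\iota_{i}H_{x,s}\,dr\Big).
\]
In the new trivialization, the connection in \eqref{eq:lich} therefore reads
\begin{equation}\label{eq:conn}
\pa_{i}+c_{\ep}\big(\ep^{-2}\Gamma'_{i}(U)+\Gamma''_{i}(U)\big),\qquad\Gamma'_{i}(0)=0.
\end{equation}
The functions $\Gamma'_{i},\Gamma''_{i}$ are independent of $\ep$. The function $\Gamma'_{i}$ takes values in the scalar $2$-forms on $X\times I$ at $(x,s)$, and does not depend on $S$, $D$ or $B$. The potential in \eqref{eq:lich} becomes $c_{\ep}(V_{\ep}(U))$, where $V_{\ep}$ is a polynomial in $\ep$ and $V_{0}(0)=B^{2}+\rho$.

\emph{Step 2: the limit.} Replace $U$ by $\ep U$, so as to obtain normal coordinates for $g/\ep^{2}$. Then $\ep$ times \eqref{eq:conn} becomes
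\[
\pa_{i}+c_{\ep}\big(\ep^{-1}\Gamma'_{i}(\ep U)+\ep\,\Gamma''_{i}(\ep U)\big).
\]
Use $c_{\ep}$ to identify operators with $\End(D)$-valued forms. Since $\Gamma'_{i}(0)=0$, all Taylor coefficients at $0$ of the coefficients of $\bA_{\ep}^{2}$ are now polynomials in $\ep$. By \eqref{eq:wick}, composition is also polynomial in $\ep$, and at $\ep=0$ it is the exterior product. At $\ep=0$, the operator itself is $\mathcal H+B^{2}$, where $B^{2}$ is evaluated at $(x,y)$ and
\begin{equation}\label{eq:model}
\mathcal H=-\frac12\sum_{i}\Big(\pa_{i}+\sum_{j}\Omega_{ij}U^{j}\Big)^{2}+\rho,\qquad\Omega_{ij}=\pa_{j}\Gamma'_{i}(0).
\end{equation}
By Subsection \ref{sub:heat}, $\Phi_{j,\ep}$ is a polynomial in $\ep$, and $\Phi_{j,0}$ is the value at $U=0$ of the solution of \eqref{eq:transport} for $\mathcal H+B^{2}$. All choices can be made locally smoothly in $(x,y,s)$, so the coefficients of this polynomial are smooth forms.

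Let $\Psi_{j}$ be the solution of \eqref{eq:transport} for $\mathcal H$, and put $\tau_{j}=\Psi_{j}(0)$. The coefficients of $\mathcal H$ are even scalar forms, so they commute with the constant $B^{2}$. By uniqueness of formal solutions,
\begin{equation}\label{eq:factor}
\sum_{j}u^{j}\Phi_{j,0}=\Big(\sum_{j}u^{j}\tau_{j}\Big)\exp(-uB^{2}).
\end{equation}
Give a $k$-form times a monomial of degree $l$ in $U$ the order $k-l$. Then $\mathcal H$ raises the order by $2$, and the corresponding $m$ has order $0$. By \eqref{eq:transport}, $\Psi_{j}$ has order $2j$. Thus $\tau_{j}$ is a $2j$-form on $X\times I$. It depends only on the metric, and it is globally defined and smooth, since it equals $\Phi_{j,0}$ in the case $B=d$. Put
\[
\tau=\sum_{j}(2i\pi)^{-j}\tau_{j}.
\]
Now \eqref{eq:local} follows from \eqref{eq:ch0B}, \eqref{eq:ch0A} and \eqref{eq:factor}.

\emph{Step 3: the weights of $\tau^{\pm}$.} Take for $S$ a point, with $D=\C$ and $B=d$. By \eqref{eq:bismut},
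\[
\bA_{\ep}^{+}=\ep\big(\db+\db^{*}+2c(\pa\theta)\big),\qquad
\bA_{\ep}^{-}=\ep\big(\db+\db^{*}-2c(\db\theta)\big).
\]
The operators $c(\pa\theta)$ and $c(\db\theta)$ have degrees $-1$ and $1$. Hence $(\bA^{+}_{\ep})^{2}$ has degrees $\le0$, and so does its heat kernel. By \eqref{eq:Phi}, $\Phi_{j,\ep}^{+}$ has weights $\le0$, and the same holds for $\tau^{+}$. Likewise, $\tau^{-}$ has weights $\ge0$.

\emph{Step 4: $\tau$ is closed.} The forms $\ch_{u}(\bA_{\ep})$ are closed. So are their constant terms, and so is the limit \eqref{eq:local}. Given functions $f_{0},\dots,f_{k}$ on $X$, take $S=\R^{k+2}$ with coordinates $y^{0},\dots,y^{k+1}$, and $D=\C$, with
\[
B=d+\eta,\qquad\eta=y^{0}f_{0}\,dy^{k+1}+\sum_{j=1}^{k}f_{j}\,dy^{j}.
\]
Then $\ch^{0}(B)=e^{-d\eta/2i\pi}$ is closed, so that $p_{*}[q^{*}d\tau\wedge e^{-d\eta/2i\pi}]=0$. At $y=0$, the coefficient of $dy^{0}\wedge\dots\wedge dy^{k+1}$ in this identity gives
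\[
\int_{X}d\tau\wedge f_{0}\,df_{1}\wedge\dots\wedge df_{k}=0
\]
as a form on $I$. The forms $f_{0}\,df_{1}\wedge\dots\wedge df_{k}$ span all forms on $X$, so $d\tau=0$. Thus $\tau$ is admissible. \qed

\section{The case of projections, and the main theorem}\label{sec:proj}

In Subsection \ref{sub:projection}, we check that $\bA_{\ep}$ is admissible and deduce \eqref{eq:intro3}. In Subsection \ref{sub:end}, we combine this with Theorem \ref{thm:emb}.

\subsection{The formula for a projection}\label{sub:projection}
For each compact complex manifold $X$, fix a Hermitian metric, and put $\tau_{X}=\{\tau\}\in\HBC(X)$, with $\tau$ as in Theorem \ref{thm:local}.

\begin{theorem}\label{thm:proj}
For every compact complex manifold $S$ and every $\sF\in\Db(X\times S)$,
\[
\cBC(Rp_{*}\sF)=p_{*}\big[q^{*}\tau_{X}\,\cBC(\sF)\big].
\]
\end{theorem}

\begin{proof}
Represent $\sF$ by a pair $(D,B'')$, and choose a metric on $D$. Write $B''=\n''^{D}+C''$, where $\n''^{D}$ is the part of form degree $1$. Then
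\[
B=B''+B'=\n^{D}+C,\qquad C=C''+(C'')^{*},
\]
with $\n^{D}$ unitary. Let $A''$ be the superconnection on $\cD$ of Subsection \ref{sub:direct}, and put
\[
A''_{\ep}=\ep^{N^{X}}A''\ep^{-N^{X}}=\n''^{S}+\ep\n''^{X}+c_{\ep}(C'').
\]
By \eqref{eq:gauge} and Theorem \ref{thm:direct}, $\cBC(A''_{\ep})=\cBC(Rp_{*}\sF)$.

We have $c(e)^{*}=c(-\overline{e})$ for every covector $e$, so $c_{\ep}$ commutes with $*$. By \eqref{eq:bismut},
\[
A''_{\ep}+A'_{\ep}=\n^{S}+\ep\Dir+\ep\,c(\db\theta-\pa\theta)+c_{\ep}(C).
\]
On the other hand, $\ep^{-2}c_{\ep}(H)=\ep s\,c(d\theta)+ds\,c(\theta)$. Comparing with \eqref{eq:defA}, we see that $\bA_{\ep}$ is of Dirac type, and that
\[
\bA_{\ep}^{+}=A''_{\ep}+\big(A'_{\ep}+2\ep\,c(\pa\theta)\big),\qquad
\bA_{\ep}^{-}=A'_{\ep}+\big(A''_{\ep}-2\ep\,c(\db\theta)\big).
\]
The expressions in large parentheses have degrees $-1$ and $1$. So $\bA_{\ep}$ is admissible for $A''_{\ep}$.

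By Theorem \ref{thm:adm}, $\{\ch_{u}(\bA_{\ep})\}=\cBC(Rp_{*}\sF)$ for all $u,\ep>0$. By Proposition \ref{prop:forms}(3), $\ch^{0}(\bA_{\ep})$ is admissible and has the same class. For the same reasons, $\ch^{0}(B)$ is a closed form of weight $0$ that represents $\cBC(\sF)$. It remains to let $\ep\to0$, using Theorem \ref{thm:local} and Proposition \ref{prop:forms}(2) and (4).
\end{proof}

\subsection{A proof of Theorem \ref{thm:main}}\label{sub:end}
Let $j=(\mathrm{id},f):X\to X\times Y$ be the graph embedding, and let $p,q$ be the projections of $X\times Y$ on $Y,X$. Then $pj=f$ and $qj=\mathrm{id}$, and the normal bundle of $j$ is $f^{*}TY$. For $\sF\in\Db(X)$, the projection formula gives $j_{*}\sF\simeq Lq^{*}\sF\otimes^{L}j_{*}\cO_{X}$. By Proposition \ref{prop:ch} and Theorem \ref{thm:emb},
\[
\cBC(j_{*}\sF)=j_{*}\big[\cBC(\sF)\,f^{*}\Td(TY)^{-1}\big].
\]
Since $Rf_{*}\sF=Rp_{*}j_{*}\sF$, Theorem \ref{thm:proj} and the projection formula in Bott-Chern cohomology yield
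\begin{equation}\label{eq:last}
\Td(TY)\,\cBC(Rf_{*}\sF)=f_{*}\big[\tau_{X}\,\cBC(\sF)\big].
\end{equation}
The class $\tau_{X}$ is independent of $Y$, $f$ and $\sF$. Taking $Y=X$, $f=\mathrm{id}$ and $\sF=\cO_{X}$ in \eqref{eq:last} gives $\tau_{X}=\Td(TX)$. By additivity, $\cBC(Rf_{*}\sF)=\cBC(f_{!}\sF)$. So \eqref{eq:last} is \eqref{eq:main}. \qed

\end{document}
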